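\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle#1\rangle}

\begin{document}

\title{An irreducibility property of the polynomials $F(t,t^n)$}
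\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an irreducible polynomial $F(x,y)$, a conjecture of Schinzel says that $F(t,t^n)$ is irreducible up to cyclotomic factors for large $n$, unless a monomial substitution already factors $F$. The reciprocal case has remained open. We prove the conjecture under a condition on the leading coefficient of $F$ in $y$, which holds for the one-parameter families of Dehn surgeries on hyperbolic knots. For arbitrary $F$, we prove it for all but $o(\log X)$ of the integers $n\le X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $F(x,y)\in\Z[x,y]$ be irreducible over $\Q$, with a two-dimensional Newton polygon. We write $J$ for its degree in $y$ and $P(x)$ for the coefficient of $y^J$, and put
\[
f_n(t)=F(t,t^n).
\]
The \emph{non-cyclotomic part} of $f_n$ is what remains after removing powers of $t$ and cyclotomic factors. A factorization of $F(x,x^ny^e)$ gives one of $f_n$ on setting $y=1$. We therefore call $n\ge1$ \emph{admissible} if $F(x,x^ny^e)$ is irreducible in $\Q[x^{\pm1},y^{\pm1}]$ for every $e\ge1$. An admissible $n$ is \emph{exceptional} if the non-cyclotomic part of $f_n$ is not irreducible.

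In 1965, Schinzel~\cite{Sch65} made a conjecture on the factorization of lacunary polynomials. For the exponents $(1,n)$, it amounts to the finiteness of the set of exceptional $n$ (see Remark~\ref{rem:Kummer}). He proved his conjecture for non-reciprocal polynomials, and the general case is open; see \cite[Section~6.2]{Sch00} and \cite[Section~2]{AmSo}. Here $F$ is \emph{reciprocal} if $F(x^{-1},y^{-1})/F(x,y)$ is a monomial up to sign. The following theorems allow reciprocal $F$.

\begin{theorem}
\label{thm:finite}
Suppose that, for every root $\alpha$ of $P$, the field $\Q(\alpha)$ has at most one place at which $|\alpha|>1$. Then only finitely many $n$ are exceptional.
\end{theorem}

The hypothesis holds, for instance, if $P$ is a monomial times a product of cyclotomic, Pisot and Salem polynomials. With no hypothesis, we come close to finiteness.

\begin{theorem}
\label{thm:sparse}
For every $F$ there is a constant $B$ such that, for each $C>1$ and all sufficiently large $X$, the interval $[X,CX]$ contains at most $B$ exceptional integers. In particular, the number of exceptional $n\le X$ is $o(\log X)$.
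\end{theorem}

We do not prove finiteness for every $F$, and we do not treat $F(t^a,t^b)$ with both exponents growing.

Reciprocal polynomials arise from Dehn surgery. If $A_K(L,M)$ is the $A$-polynomial of a knot $K$, then $p/q$-surgery leads to the polynomial $A_K(t^{-p},t^q)$. Its factorization, with one of $p,q$ fixed, is the problem studied by Filaseta and Garoufalidis~\cite{FiGa}.

\begin{corollary}
\label{cor:surgery}
Let $K$ be a hyperbolic knot and $k\neq0$ an integer. Let $F$ be an irreducible factor of $A_K(x^{-k},y)$ or of $A_K(y,x^{-k})$ with a two-dimensional Newton polygon. Then only finitely many $n$ are exceptional for $F$.
\end{corollary}

Let us recall some earlier work. Salem~\cite{Sal} treated $t^nP(t)\pm t^{\deg P}P(1/t)$ for a Pisot polynomial $P$. Explicit results on non-reciprocal factors of $f_n$ are given in \cite{SSS,Fil}. Particular reciprocal families are considered in \cite{Fil,FiGa}, some of them under Lehmer's conjecture. Garoufalidis and Jeon~\cite{GaJe} gave linear lower bounds for the degrees of the non-cyclotomic factors of Dehn surgery polynomials. Their bounds also depend on Lehmer's conjecture, except in ranges where Dimitrov's theorem~\cite{Dim} applies.

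Our application to Dehn surgery is motivated by the work of Kitano and Nozaki~\cite{KiNo}. They read off from the Newton polygon of $A_K$ that the eigenvalues in certain surgeries are algebraic integers, and deduce that Reidemeister torsions are integral. Our proof uses integrality properties of the power sums of the roots of a single factor of $f_n$. These sums satisfy the Gauss congruences, which also underlie \cite{Dob,Dim}, and they satisfy the linear recurrence given by $f_n$. Section~\ref{sec:sums} removes the effect of the roots of $P$ and bounds the sums by a discriminant argument in the spirit of \cite{Mig}. Section~\ref{sec:vanishing} shows that the congruences and the recurrence force almost all terms to vanish. Its main outside ingredient is an estimate of Duke, Friedlander and Iwaniec~\cite{DFI}. The theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}
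We argue along a sequence of pairs $n\le n'\le Cn$ with $N:=n\to\infty$, and pass to subsequences freely. Implied constants may depend on $F$, $C$ and other fixed parameters. We write $a\la b$ for $a\le N^{o(1)}b$, and $a\approx b$ for $a\la b\la a$. Thus a non-zero integer of size $N^{O(1)}$ has $\la1$ divisors. We fix a smooth function $\phi\ge0$, supported in $(1/2,3)$ and equal to $1$ on $[1,2]$. A \emph{non-cyclotomic factor} is a monic irreducible factor of the non-cyclotomic part.

\subsection{The roots of $f_n$}
\begin{lemma}
\label{lem:basic}
\textup{(1)} The cyclotomic factors of $f_n$ have bounded orders and multiplicities.

\textup{(2)} A non-cyclotomic factor divides at most $J$ of the polynomials $f_n$.

\textup{(3)} For large $n$, the non-cyclotomic factors of $f_n$ are simple and prime to $P$.
\end{lemma}

\begin{proof}
The curve $F=0$ contains no translate of a one-dimensional subtorus, so it has finitely many torsion points~\cite{Lan}. A non-zero root has multiplicity less than the number of terms. This gives (1). For (2), a root $\tau$ has distinct powers, and $F(\tau,y)$ is a non-zero polynomial of degree at most $J$.

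The factors of $f_n$ in $\Z[t]$ have bounded Mahler measure. Hence those of bounded degree form a finite set, and by (2) the degrees of non-cyclotomic factors tend to infinity. A multiple root gives a common zero of $F$ and $xF_x+nyF_y$. These are coprime, as the exponents of $F$ are not collinear. So multiple roots have bounded degree, and (3) follows.
\end{proof}

Let $\cV$ consist of $\infty$ and the primes dividing the leading coefficient of $P$. At every other prime, the roots of $Pf_nf_{n'}$ are integral. For $v\in\cV$, embed $\overline\Q$ in $\overline\Q_v$. The roots $\tau$ of $Pf_nf_{n'}$ are bounded at $v$, and the equation gives
\begin{equation}
\label{eq:P}
|P(\tau)|_v\ll|\tau|_v^{-N}\qquad\text{if }|\tau|_v>1.
\end{equation}
Fix $\kappa>1$ smaller than every $|\alpha|_v>1$ with $P(\alpha)=0$. We call a root $\tau\ne0$ \emph{outer} at $v$ if $|\tau|_v>\kappa$, and \emph{ordinary} otherwise. There are $O(1)$ outer roots, since $\prod_\tau\max(1,|\tau|_v)\ll1$. By \eqref{eq:P}, each lies within $\exp(-c_0N)$ of a root $\alpha$ of $P$ with $|\alpha|_v>1$, where $c_0>0$ is fixed.

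For a polynomial whose roots are roots of $Pf_nf_{n'}$, its \emph{type} records, for each such pair $(v,\alpha)$, the number of its outer roots near $\alpha$. The factors of the $f_n$ have only finitely many types.

\begin{lemma}
\label{lem:roots}
\textup{(1)} If $v$ is finite, then $|\tau|_v^N\ll1$ for ordinary $\tau$.

\textup{(2)} Let $v=\infty$ and $|z|_+=\max(1,|z|)$. For small fixed $\eps>0$, the ordinary roots satisfy $|\tau|_+^N\ll N^{\deg P}$ and $\sum_\tau|\tau|_+^{7\eps N}\ll N$.

\textup{(3)} Let $z_\tau\ll1$ have the same argument as $\tau$, and let $1\le M\ll N$. Then
\[
\sum_{M\le m\le2M}\Bigl|\sum_\tau a_\tau z_\tau^m\Bigr|^2\ll N\sum_\tau|a_\tau|^2|z_\tau|_+^{6M}.
\]
\end{lemma}

\begin{proof}
For (1), use \eqref{eq:P} and note that $|P(\tau)|_v\gg1$ when $1<|\tau|_v\le\kappa$.

By Descartes' rule, the argument of a polynomial with $O(1)$ terms varies by $O(1)$ along a ray free of zeros. The argument principle then shows that each sector of angle $1/N$ contains $O(1)$ of the roots $\tau$. Let $\theta$ be the angular distance from $\tau$ to the nearest root of $P$ on the unit circle, or $\theta=1$ if there is none. If $1+1/N<|\tau|\le\kappa$, then \eqref{eq:P} gives $|\tau|^N\ll(\theta+1/N)^{-\deg P}$. This yields (2) when $7\eps\deg P<1$.

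Summing by parts twice gives $\sum_m\phi(m/M)z^m\ll M(1+M|1-z|)^{-2}|z|_+^{3M}$ for $z\ll1$. Insert the weight $\phi(m/M)$ in (3), expand the square and take $z=z_\tau\bar z_{\tau'}$. The count in sectors gives $\sum_{\tau'}M(1+M|1-z_\tau\bar z_{\tau'}|)^{-2}\ll N$, and (3) follows from $2|ab|\le|a|^2+|b|^2$.
\end{proof}

\subsection{Multiples of $F$}
The exponents of $G\in\Q[x^{\pm1},y,y']$ are vectors $\nu=(i,j,j')\in\Z\times\Z_{\ge0}^2$, and we denote its coefficients by $G_\nu$. A \emph{row} is a set of exponents with $j,j'$ fixed. We let $G$ act on sequences by
\[
Ga(m)=\sum_\nu G_\nu\,a(m+\ang\nu),\qquad\ang\nu=i+jn+j'n'.
\]
For fixed $\nu\neq0$ and large $N$, we have $\ang\nu\neq0$ and $\ang\nu\ge-O(1)$. Put
\[
H_r=P(x)^{r+1}F(x,y)F(x,y').
\]

\begin{lemma}
\label{lem:avoid}
For every $s$ there is $J_0$ with the following property. For every $r$, there is a finite set $\cG$ of multiples of $H_r$, with constant term $1$ and degree at most $J_0$ in $y$ and $y'$, such that any set $\cB$ with at most $s$ points in each row misses all non-zero exponents of some $G\in\cG$.
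\end{lemma}

\begin{proof}
We first show that a linear functional $\psi$ on $\Q[x^{\pm1},y]$ is zero if it kills the ideal $(F)$ and is non-zero on boundedly many monomials in each row. The Laurent polynomials $a_j=\sum_i\psi(x^iy^j)x^{-i}$ have boundedly many terms and satisfy the recurrence in $j$ with characteristic polynomial $F(x,\cdot)$. So $a_j=\sum_\lambda A_\lambda\lambda^j$, where $\lambda$ runs over its roots, viewed as Puiseux series in $x$. No $\lambda$ is a monomial.

Suppose that some $A_\lambda\neq0$, and let $a$ be the least order of such a $\lambda$. For fixed $i$ and large $j$, the coefficient of $x^{aj+i}$ in $a_j$ is an exponential polynomial $E_i(j)$, whose bases are leading coefficients of the $\lambda$. Infinitely many $E_i$ are non-zero. Otherwise $\sum_{\operatorname{ord}\lambda=a}A_\lambda\lambda^j$ would be an exponential polynomial with monomial bases, against linear independence. Choose $e$ such that the $e$th powers of the leading coefficients generate a torsion-free group. On some residue class modulo $e$, infinitely many $E_i$ are non-zero, and they lie in an integral domain. Any finite number of them are therefore simultaneously non-zero for infinitely many $j$, a contradiction.

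Now let $\psi$ be a functional on $\Q[x^{\pm1},y,y']$, supported on $\cB\cup\{0\}$, which kills the ideal $(F(x,y)F(x,y'))$. Apply the above to $A(x,y)\mapsto\psi(Ay'^jF(x,y'))$, and then to $A(x,y')\mapsto\psi(Ay^j)$. We get $\psi=0$. By duality, some multiple $G_1$ of $F(x,y)F(x,y')$ has constant term $1$ and no other exponent in $\cB$. The sets $\cB$ form a compact space, so finitely many $G_1$ suffice. They determine $J_0$.

Finally, take $G=G_1(1-x^LA_L(x))$, where $A_L$ is a polynomial of degree less than $(r+1)\deg P$ with $x^LA_L\equiv1\bmod P^{r+1}$ in $\Q[x^{\pm1}]$. For large and widely spaced $L$, the new exponents form disjoint sets. The rows concerned contain boundedly many points of $\cB$, so a fixed finite list of $L$ suffices.
\end{proof}

\begin{lemma}
\label{lem:prime}
Let $n$ be admissible, and let $U_1,U_2\in\Q[t]$ have $O(1)$ terms and degree $O(N)$. If $f_n$ divides $U_1U_2$ in $\Q[t^{\pm1}]$, then along a subsequence it divides $U_1$ or $U_2$.
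\end{lemma}

\begin{proof}
Write $f_n=t^{Jn}P-E$. At infinity we have $1/f_n=\sum_{i\ge0}E^i(t^{Jn}P)^{-i-1}$, and the degrees of the summands drop by at least $n-O(1)$ at each step. For large fixed $k$, the Laurent polynomial $T=P^kU_1U_2/f_n$ is thus a truncation of the contribution of $i<k$. So it has $O(1)$ terms.

Let $\Lambda$ be the abelian group generated by symbols for $1$, $n$ and the exponents of $U_1,U_2,T$, modulo the relations that hold for all large $N$. By a diagonal argument, we may assume that every other relation holds only finitely often. Then $\Lambda$ is free, and for large $N$ the identity $P^kU_1U_2=f_nT$ lifts to $\Q[\Lambda]$, with $f_n$ replaced by $F(x,y)$. Since $x$ specializes to $t$, it is primitive in $\Lambda$. So the saturation of $\ang{x,y}$ has a basis $x,z$ with $y=x^iz^e$, where $i\equiv n\bmod e$. By admissibility, $F$ is prime in $\Q[\Lambda]$. It does not divide $P$, so it divides the lift of $U_1$ or $U_2$.
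\end{proof}

\subsection{Inverses modulo an integer}
We write $\bar k$ for a modular inverse. The next bound goes back to Heath-Brown~\cite{HB}.

\begin{lemma}
\label{lem:energy}
Let $K<q\le N^{O(1)}$. The number of solutions of $\bar k_1+\bar k_2\equiv\bar k_3+\bar k_4\bmod q$ with $1\le k_i\le K$ is $\la K^2+K^{7/2}q^{-1/2}$.
\end{lemma}

\begin{proof}
Let $r(c)\le K$ count the solutions of $\bar k_1+\bar k_2\equiv c$. We must bound $\sum r(c)^2$. Choose $1\le b\le\sqrt{qK}$ and $|a|\le\sqrt{q/K}$ with $cb\equiv a$. A solution satisfies $b(k_1+k_2)-ak_1k_2=qz$ with $z\ll K^{3/2}q^{-1/2}$.

If $a\neq0$, then $(ak_1-b)(ak_2-b)=b^2-aqz$. The left side vanishes for at most two solutions, so $r(c)\la1+K^{3/2}q^{-1/2}$. This suffices, as $\sum r(c)\le K^2$. If $a=0$, then $\gcd(k_1+k_2,q)\ge\sqrt{q/K}$. There are $\la K^{5/2}q^{-1/2}$ such pairs in all, and we use $r(c)\le K$.
\end{proof}

\begin{theorem}[Duke, Friedlander and Iwaniec~\cite{DFI}]
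\label{thm:DFI}
Let $a\ne0$ be an integer, and let $\alpha_k$ and $\gamma_l$ be complex numbers supported on $[A,2A]$ and $[A',2A']$. For $\eta>0$,
\[
\sum_{\gcd(k,l)=1}\alpha_k\gamma_l\exp(2\pi ia\bar k/l)\ll_\eta\|\alpha\|_2\|\gamma\|_2(|a|+AA')^{3/8}(A+A')^{11/48+\eta}.
\]
\end{theorem}

\section{Power sums and algebraic integers}
\label{sec:sums}
Let $g$ be a non-cyclotomic factor of $f_n$, and let $g'\in\Q[t]$ be a monic polynomial \emph{of the same type}. We consider two cases:
\begin{itemize}
\item[(I)] $n'=n$, and $g'$ is a fixed polynomial whose roots are non-zero roots of $P$;
\item[(II)] $g'$ is a non-cyclotomic factor of $f_{n'}$, and $f_n$, $f_{n'}$ have no common non-cyclotomic factor.
\end{itemize}
For $m,d\ge1$ put
\[
\sigma(m)=\sum_{g(\tau)=0}\tau^m-\sum_{g'(\tau)=0}\tau^m,\qquad\rho(m)=\frac{\sigma(m)}m,\qquad\beta_d=db_d=\sum_{e\mid d}\mu(d/e)\sigma(e).
\]
Then $\sigma(m)=\sum_{d\mid m}\beta_d$ and
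\begin{equation}
\label{eq:series}
\frac{\prod_{g(\tau)=0}(1-\tau X)}{\prod_{g'(\tau)=0}(1-\tau X)}=\exp\Bigl(-\sum_m\rho(m)X^m\Bigr)=\prod_d(1-X^d)^{b_d}.
\end{equation}
The Gauss congruences say that a series in $1+X\Z_\ell[[X]]$ has all its exponents $b_d$ in $\Z_\ell$. For a small fixed $\eps>0$, define
\[
U(m)=\sum_{d\mid m,\ d\le\eps N}\beta_d,\qquad\rho^+(m)=\rho(m)-\frac{U(m)}m=\sum_{d\mid m,\ d>\eps N}\frac{b_d}{m/d}.
\]

Let $R$ be fixed, and let $r$ be fixed and large in terms of $R$. At each $v\in\cV$, the outer roots of $g$ and $g'$ form pairs $\tau,\tau'$ near a common root $\alpha$ of $P$. We choose $\eps$, independently of $R$, so that Lemma~\ref{lem:roots}(2) holds and $\tau^m-\tau'^m$ is exponentially small in $N$ for $m\le\eps N$. The operator $P^r$ sends the sequence $(\tau^m-\tau'^m)/m$ to
\begin{equation}
\label{eq:integral}
\int_{\tau'}^\tau P(z)^rz^{m-1}\,dz.
\end{equation}
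Expanding in powers of $z-\alpha$ shows that this too is exponentially small at $v$, for all $m\le RN$.

\begin{lemma}
\label{lem:size}
We have
\begin{enumerate}
\item $\sum_{M\le m\le\min(2M,\eps N)}\sigma(m)^2\ll N^2$ for $M\ge1$,
\item $\sum_{d\le\eps N}\beta_d^2/d\la N$,
\item $\sum_{\eps N/2\le m\le RN}|P^r\rho(m)|^2\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work at $v=\infty$, where the outer roots are negligible by the above. Part (1) follows from Lemma~\ref{lem:roots}.

For (2), let $\tau,\tau'$ run over the roots of $g$. Put $z_\tau=\tau$ if $|\tau|\le1$ and $z_\tau=1/\bar\tau$ otherwise, and let $\xi=1-1/N$. Then $1-\xi|z_\tau|^2\ge1/N$ and $|1-\xi z_\tau\bar z_{\tau'}|\ge\xi|\tau-\tau'|/(|\tau|_+|\tau'|_+)$. The primitive integral multiple of $g$ has bounded Mahler measure, and its discriminant is a non-zero integer. Hence
\[
\sum_{m\ge1}\frac{\xi^m}m\Bigl|\sum_\tau z_\tau^m\Bigr|^2=-\sum_{\tau,\tau'}\log|1-\xi z_\tau\bar z_{\tau'}|\ll N\log N.
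\]
The outer roots contribute $O(1)$ to $\sum z_\tau^m$. For ordinary $\tau$ with $|\tau|>1$, we have $\tau^m-z_\tau^m=m\log|\tau|\int_0^2(\tau|\tau|^{-u})^mdu$. For the sum over these $\tau$ and $M\le\eps N$, Lemma~\ref{lem:roots} gives
\[
\sum_{M\le m\le2M}\Bigl|\sum_\tau(\tau^m-z_\tau^m)\Bigr|^2\ll M^2N\sum_\tau(\log|\tau|)^2|\tau|^{6M}\ll M^2.
\]
The same applies to $g'$ in case (II), while in case (I) its ordinary roots contribute $O(1)$. Thus $\sum_{m\le\eps N}\sigma(m)^2/m\ll N\log N$. Now (2) follows from $\beta_d^2\la\sum_{e\mid d}\sigma(e)^2$.

For (3), an ordinary root contributes $\pm\int_0^1u^{m-1}P(u\tau)^r\tau^mdu$ to $P^r\rho(m)$. Let $\eps N/2\le M\le RN$. By \eqref{eq:P} and Lemma~\ref{lem:roots}(2),
\[
|P(u\tau)|^r|\tau|_+^{3M}\ll1+(1-u)^rN^{3R\deg P}.
\]
So Lemma~\ref{lem:roots}(3) bounds the $\ell^2$-norm on $[M,2M]$ by a constant times
\[
\int_0^1Nu^{M-1}\bigl(1+(1-u)^rN^{3R\deg P}\bigr)du\ll1.\qedhere
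\]
\end{proof}

\begin{lemma}
\label{lem:integral}
If $\eps$ is small, then $b_d\in\Z$ for $d\le\eps N$, and every $b_d$ is integral at the primes outside $\cV$. The numbers $P^r\rho^+(m)$, $m\le RN$, have a bounded common denominator.
\end{lemma}

\begin{proof}
If $\ell\notin\cV$, then \eqref{eq:series} is $\ell$-integral, and so are the $b_d$. The integers $m/d$ in the definition of $\rho^+$ are bounded. It remains to consider a prime $\ell\in\cV$.

Both $b_d$ and $\rho^+$ are additive under products of series. Factor \eqref{eq:series} over $\Q_\ell$ as $S_1S_2$, where $S_1$ comes from the ordinary roots and $S_2$ from the outer roots. For $S_2$, the $b_d$ with $d\le\eps N$ are exponentially small, and by \eqref{eq:integral} so is $P^r\rho^+$.

By Lemma~\ref{lem:roots}(1), the $m$th coefficient of $S_1$ has $\ell$-adic size at most $C_1^{m/N}$ for a fixed $C_1$. Take $C_1^\eps<2$. Then the truncation $A$ of $S_1$ at degree $\eps N$ lies in $1+X\Z_\ell[X]$, and the first paragraph applies to it. The series $S_1/A$ is $1$ up to degree $\eps N$, so its $b_d$ vanish there and its $\rho^+$ equals its $\rho$. Its coefficients up to degree $O(N)$ are bounded. The same holds for its logarithm, since boundedly many terms of the logarithmic series contribute.
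\end{proof}

\begin{corollary}
\label{cor:recurrence}
Fix $J_0$, and let $r$ be large. If $G$ is a fixed multiple of $H_r$ of degree at most $J_0$ in $y$ and $y'$, then $GU(m)=0$ for all but $\la1$ integers $m\in[1,8N]$.
\end{corollary}

\begin{proof}
Take $R=9+2CJ_0$. Lemma~\ref{lem:size}(2) gives $\sum_{m\ll N}U(m)^2\la N^2$. As $\rho^+$ vanishes up to $\eps N$, Lemma~\ref{lem:size}(3) then gives $\sum_{m\le RN}|P^r\rho^+(m)|^2\la1$. By Lemma~\ref{lem:integral}, only $\la1$ of the terms are non-zero. For any sequence $a$,
\begin{equation}
\label{eq:Leibniz}
P^{r+1}(ma)=m\,P^{r+1}a+(r+1)\,xP_xP^ra.
\end{equation}
So $P^{r+1}(\sigma-U)$ is non-zero at $\la1$ points of the range. Finally, $G\sigma=0$, because $G(\tau,\tau^n,\tau^{n'})=0$ at every root of $gg'$.
\end{proof}

Given $\delta\in(0,1)$, we take $\cG$ from Lemma~\ref{lem:avoid} with $s=\lceil2/\delta\rceil$ and $r$ large. For large $N$ and each $k\le8N$, some $G\in\cG$ is \emph{adapted} to $k$, in the sense that
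\[
\gcd(k,\ang\nu)\le N^\delta\quad\text{for all non-zero exponents $\nu$ of $G$}.
\]
Indeed, inside a fixed box, the numbers $\ang\nu$ in one row have bounded pairwise gcds. So at most $s$ of them violate this inequality.

\section{Vanishing of the exponents $b_d$}
\label{sec:vanishing}
In the first two subsections, we read $\beta_d$ and $b_d$ as $0$ for $d>\eps N$. Since $|\beta_d|\ge d$ when $\beta_d\ne0$, Lemma~\ref{lem:size}(2) gives
\begin{equation}
\label{eq:count}
\#\{d:|\beta_d|\ge\lambda\}\la N/\lambda,\qquad\sum_{|\beta_d|\ge\lambda}1/d\la N/\lambda^2.
\end{equation}
We also use the identity
\begin{equation}
\label{eq:Mobius}
\sum_{e\mid d}\mu(d/e)U(el)=\sum_{l'\mid l}\beta_{dl'}\qquad\text{for }\gcd(d,l)=1.
\end{equation}

\subsection{The middle range}
Let $\delta>0$ be small and fixed.

\begin{lemma}
\label{lem:AP}
If $\lambda\ga N^{1/2+\delta}$ and $kY\le8N$, then $|U(kl)|\ge\lambda$ for $\la N/\lambda+YN^{-\delta}$ integers $l\le Y$.
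\end{lemma}

\begin{proof}
We may assume $\lambda\la N$, since $|U|\la N$. Take $G$ adapted to $k$. For all but $\la1$ of these $l$, we have $GU(kl)=0$. Then some $kl+\ang\nu$ with $\nu\ne0$ has a divisor $d$ with $|\beta_d|\ga\lambda$. Here $\gcd(k,d)\le N^\delta$, so each pair $(\nu,d)$ accounts for at most $1+YN^\delta/d$ values of $l$. Apply \eqref{eq:count}.
\end{proof}

\begin{lemma}
\label{lem:beta}
We have $|\beta_d|\la d+N^{1/2}$.
\end{lemma}

\begin{proof}
Suppose $\lambda=|\beta_d|\ge N^{1/2+\delta}$, and consider the primes $p\le N/d$ not dividing $d$. All but $\la N/\lambda$ of them have $|\beta_{dp}|<\lambda/2$. For these, \eqref{eq:Mobius} gives $e\mid d$ with $|U(ep)|\ga\lambda$. By Lemma~\ref{lem:AP}, $N/d\la N/\lambda+N^{1-\delta}/d$, and so $\lambda\la d$. As $\delta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:multiple}
Fix $\gamma>0$, and let $Y\ge N^\gamma$ and $kY\le4N$. Then $|U(kp)-U(k)|\la N^{1/2+\delta}$ for all but a proportion $o(1)$ of the primes $p\in(Y,2Y]$.
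\end{lemma}

\begin{proof}
For $p\nmid k$, the difference is $\sum_{e\mid k}\beta_{ep}$. By Lemma~\ref{lem:beta}, we need only consider $e$ with $D=eY\ge N^{1/2+\delta}$. Let $\cQ$ be the set of our primes with $\beta_{ep}\ne0$, and put $\eta=\min(\gamma,\delta)/4$. It suffices to show $|\cQ|<YN^{-\eta}$.

Suppose not, and put $K=N/D$. Then $K\ga|\cQ|\ge N^{3\eta}$ by \eqref{eq:count}. Choose $Z\in\{KN^{-\eta},KN^{-2\eta}\}$ with $Z/Y\notin(N^{-\eta/2},N^{\eta/2})$. There are $\ga YZN^{-\eta}\ge KN^\eta$ pairs consisting of $p\in\cQ$ and a prime $p'\in(Z,2Z]$ not dividing $e$. Discard the $\la K$ pairs with $\beta_{epp'}\neq0$.

By Lemma~\ref{lem:beta}, we have $D\le|\beta_{ep}|\la D$ and $\beta_e=o(D)$. If $Z<Y$, then $\beta_{ep'}=o(D)$. If $Z>Y$, then $\beta_{ep'}$ is zero or has size at least $DN^{\eta/2}$. In all cases $|\beta_e+\beta_{ep}+\beta_{ep'}|\ge D/2$. By \eqref{eq:Mobius}, $|U(e'pp')|\ga D$ for some $e'\mid e$. But Lemma~\ref{lem:AP} allows only $\la K+YZN^{-\delta}$ such pairs, a contradiction.
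\end{proof}

The next proof uses an auxiliary prime, in the manner of the amplification in \cite{DFI}.

\begin{proposition}
\label{prop:middle}
For large $N$, we have $b_D=0$ whenever $N^{1/2+2\delta}\le D\le N^{1-2\delta}$.
\end{proposition}

\begin{proof}
Suppose $b_D\neq0$, and put $K=N/D$ and $A=N^{\delta/5}$. Call $k$ a \emph{peak} if $k\approx D$ and $|U(k)|\ga D$. By M\"obius inversion and Lemma~\ref{lem:beta}, every $d\approx D$ with $b_d\ne0$ is divisible by a peak.

Let $k\in(D',2D']$ be a peak, with $D'$ a power of $2$, and take $G$ adapted to $k$. Put $Y=N/(AD')$. Consider primes $p\in(A,2A]$ and $j\in(Y,2Y]$ dividing none of the non-zero shifts $\ang\nu$ of $G$. By two applications of Lemma~\ref{lem:multiple}, $\ga K$ such pairs have $|U(kpj)|\ga D$ and $GU(kpj)=0$. Hence there is a non-zero shift $h$ such that, for $\ga K$ pairs,
\begin{equation}
\label{eq:incidence}
d\mid kpj+h\quad\text{for some }d\in\cB:=\{d\ga D:b_d\ne0\}.
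\end{equation}
Here $|\cB|\la K$ and $\gcd(k,h)\le N^\delta$. Since $dN^{-\delta}>pj$, the pair $(k,d)$ determines $pj$. So $\ga K$ different $d$ occur. By \eqref{eq:count}, $\ga K$ of them are $\approx D$, and these give $\ga K$ peaks. We can thus choose a set $\cD$ of $\approx K$ peaks with the same $D'$ and $h$.

Let $E(\cD)$ count the solutions of $k_1+k_2=k_3+k_4$ in $\cD$. Let $\cD_d$ be the set of $k\in\cD$ occurring with $d$ in \eqref{eq:incidence}. Such a $k$ is congruent to $-h\bar l$ modulo $d$, where $l=pj\la K$, and each $l$ gives $\la1$ values of $k$. As $l$ is prime to $h$, we have $\gcd(d,h)\le N^\delta$. So Lemma~\ref{lem:energy}, with $q=d/\gcd(d,h)$, gives $E(\cD_d)\la K^3N^{-\delta}$. We also have $1_\cD\la K^{-1}\sum_{d\in\cB}1_{\cD_d}$. The quantity $E^{1/4}$ is the $L^4$-norm of the Fourier transform, which is monotone on non-negative functions. Therefore
\begin{equation}
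\label{eq:E}
E(\cD)\la K^3N^{-\delta}.
\end{equation}

There are $\approx K^2$ solutions $(k,p,j,d)$ of \eqref{eq:incidence} with $k\in\cD$, and $\la K^2/A$ values of $(j,d)$. By Cauchy--Schwarz, $\ga K^2A$ pairs of solutions share $(j,d)$. Since $j\nmid d$, each such pair satisfies
\begin{equation}
\label{eq:linear}
pk-p'k'=cd,\qquad c\in\Z,\quad|c|\la A.
\end{equation}
The divisor bound shows that $c=0$ for only $\la K^2$ pairs. As $(k,p,d)$ determines $j$, equation \eqref{eq:linear} has $\ga K^2A$ solutions with $c\neq0$.

On the other hand, fix $p,p'$ and $c\ne0$. Cauchy--Schwarz bounds the number of $(k,k',d)$ by $|\cB|^{1/2}E(\cD)^{1/2}$. By \eqref{eq:E}, the total is $\la A^3K^2N^{-\delta/2}=K^2AN^{-\delta/10}$, a contradiction.
\end{proof}

\subsection{The lower range}
Letting $\delta$ tend to $0$ slowly, we find $D_0\approx N^{1/2}$ and $D_1\approx N$ such that $b_d=0$ for $D_0<d\le D_1$. Let $c_q(m)$ be the Ramanujan sum, and put
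\[
u(m)=\sum_{d\mid m,\ d\le D_0}\beta_d=\sum_{q\le D_0}w_qc_q(m),\qquad w_q=\sum_{q\mid d,\ d\le D_0}b_d\in\Z.
\]
For $1\le m\ll N$, we have $|u(m)|\la N^{1/2}$, and $u(m)=U(m)$ with $\la1$ exceptions by \eqref{eq:count}. So Corollary~\ref{cor:recurrence} holds for $u$.

Call $q$ \emph{special} if the $q$th cyclotomic polynomial divides $Pf_nf_{n'}$. By Lemma~\ref{lem:basic}, special $q$ are at most a constant $q_0$.

\begin{proposition}
\label{prop:lower}
For large $N$, we have $w_q=0$ unless $q$ is special. In particular, $b_d=0$ for $q_0<d\le D_1$.
\end{proposition}

\begin{proof}
Let $H=H_r$ with $r$ large, and write $H(\zeta)=H(\zeta,\zeta^n,\zeta^{n'})$. Let $\zeta$ have order $q\le N^{1/2-\delta}$. Its angular distance from any other root of unity of order at most $D_0$ is at least $N^{-1+\delta/2}$. By Poisson summation,
\[
\sum_m\phi(m/N)\zeta^{-m}Hu(m)=N\hat\phi(0)w_qH(\zeta)+O(1).
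\]
The left side has size $\la N^{1/2}$. So all conjugates of the algebraic integer $w_qH(\zeta)$ tend to $0$, and it vanishes.

Remove the special $q$ from $u$, and denote the resulting data by $u'$, $w'_q$, $\beta'_d=db'_d$. Corollary~\ref{cor:recurrence} still holds for $u'$, and $|\beta'_d|\la N^{1/2}$. As $\delta$ was arbitrary, $w'_q$ is supported on $q\approx N^{1/2}$, where $|w'_q|\la1$. We claim that
\begin{equation}
\label{eq:S}
S:=\sum_m\phi(m/N)u'(m)^2\ll N^{2-1/100}.
\end{equation}

Write $S=\sum_d\beta'_d\sum_{d\mid m}\phi(m/N)u'(m)$. For each $d$, replace $u'(m)$ by $-\sum_{\nu\ne0}G_\nu u'(m+\ang\nu)$, where $G$ is adapted to $d$ with $\delta=1/4$. The total error is $\la N$. We are left with $O(1)$ sums
\[
\sum_{d\in\cD}\sum_{d'}\beta'_d\beta'_{d'}\sum_{d\mid m,\ d'\mid m+h}\phi(m/N),
\]
where $0\ne h\ll N$ and $\gcd(d,h)\le N^{1/4}$ for $d\in\cD$. Write $d=ck$ and $d'=cl$ with $\gcd(k,l)=1$. The inner sum is empty unless $c\mid h$, and then it equals
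\[
\frac N{ckl}\sum_{j\in\Z}\hat\phi\Bigl(\frac{jN}{ckl}\Bigr)\exp\Bigl(-2\pi i\,\frac{jh}c\,\frac{\bar k}l\Bigr).
\]
Since $\sum_{q\mid c}c_q(h)$ is $c$ if $c\mid h$ and $0$ otherwise, the terms $j=0$ contribute
\[
N\hat\phi(0)\sum_{d\in\cD}b'_d\sum_{q\mid d}w'_qc_q(h).
\]
This has size $\la N^{7/4}$, as $|c_q(h)|\le\gcd(q,h)$ and $\sum|b'_d|\la N^{1/2}$.

For $j\neq0$, fix $\eta>0$. As $ckl\la N/c$, the terms are negligible unless $|j|,c\le N^\eta$ and $k,l\ge N^{1/2-\eta}$. For each $j$ and $c$, divide the ranges of $k,l$ dyadically and separate them in the smooth weight by Mellin inversion. This costs $N^{O(\eta)}$. Since $\|\beta'\|_2^2\la N^{3/2}$, Theorem~\ref{thm:DFI} bounds the total by
\[
N^{3/2+3/8+11/96+O(\eta)}=N^{2-1/96+O(\eta)}.
\]
This proves \eqref{eq:S}.

Put $T=N^{1/2-1/400}$, and let $\cA$ be the set of $k\le D_0$ with $|u'(k)|>T$. For $k\in\cA$ and a prime $p\in(N/k,2N/k]$, we have $u'(kp)\equiv u'(k)\bmod p$. If $|u'(kp)|\le T$, then $p$ divides one of $O(T)$ non-zero integers of size $O(N)$. This excludes only $O(T)$ primes, so $|u'(kp)|>T$ for $\ga N/k$ primes. Hence $\sum_{k\in\cA}NT^2/k\la S$, that is, $\sum_{k\in\cA}1/k\la N^{-1/200}$.

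If $w'_q\neq0$, then $q$ divides some $d\approx N^{1/2}$ with $b'_d\neq0$, and such a $d$ has a divisor in $\cA$. So there are $\la N^{1/2-1/200}$ such $q$. It follows that
\[
Hu'(m)=\sum_qw'_q\sum_{\zeta\text{ of order }q}H(\zeta)\zeta^m
\]
involves $\la N^{1-1/200}$ exponentials. It vanishes at $\ga N$ consecutive integers. By Vandermonde's determinant all its coefficients vanish, so $w'=0$.
\end{proof}

\subsection{The upper range}
We return to the untruncated $\beta_d$, and put
\[
\sigma^*(m)=\sigma(m)-u(m)=\sum_{d\mid m,\ d>q_0}\beta_d,\qquad\rho^*(m)=\sigma^*(m)/m.
\]
The sequence $u$ has bounded period and equals $\sigma$ at all but $\la1$ points of $[\eps N/2,\eps N]$. So $u\ll N^{1/2}$ by Lemma~\ref{lem:size}(1). Hence parts (1) and (3) of that lemma hold for $\sigma^*$ and $\rho^*$. Also $H_r\sigma^*=0$.

Let $\cP$ be the set of minimal elements, under divisibility, of $\{q_0<d\le\eps N:b_d\ne0\}$. If $m$ has no divisor in $\cP$, then $\rho^*(m)=\rho^+(m)$. For $d\in\cP$ we have $\sigma^*(d)=db_d$, and therefore
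\begin{equation}
\label{eq:primitive}
b_d\ll N/d,\qquad\#\{d\in\cP:Y/2<N/d\le Y\}\ll Y^2.
\end{equation}

\begin{proposition}
\label{prop:upper}
Every $d\in\cP$ satisfies $d\gg N$. In particular, $|\cP|\ll1$.
\end{proposition}

\begin{proof}
Let $d_0=\min\cP$, and suppose that $K=N/d_0\to\infty$. By Proposition~\ref{prop:lower}, $K=N^{o(1)}$. Say that a rational vector is \emph{small} if its height is $K^{O(1)}$. Along a subsequence, choose a maximal subset of $\{1,n,n',d_0\}$ with no small linear relation. Each small combination $z$ of the four numbers then has a unique small coordinate vector $[z]$ with respect to this subset.

Let $d\in\cP$ be such a combination, with $N/d\gg K^{1/4}$. We claim that, for all but $O(1)$ primes $p\in(N/d,2N/d]$, there is a relation
\begin{equation}
\label{eq:edge}
pd+h=kd',\qquad d'\in\cP,\quad k\in\Z,\quad p\nmid h,\quad[d]\wedge[h]\neq0,
\end{equation}
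where $h=\ang\nu$ with $\nu$ in a fixed finite set.

Take $\cG$ from Lemma~\ref{lem:avoid} with $s=2$. Discard the $O(1)$ primes dividing $b_d$ or a denominator of $[d]$ or of some $[h]$. Within a fixed box, each row has at most one $\nu$ with $p\mid\ang\nu$. It also has at most one with $[d]\wedge[\ang\nu]=0$, since $d$ is not a small multiple of $1$. Choose $G\in\cG$ whose non-zero exponents avoid these points. At $m=pd$,
\begin{equation}
\label{eq:derivative}
0=G\sigma^*=m\,G\rho^*+(xG_x)\rho^*+n\,(yG_y)\rho^*+n'\,(y'G_{y'})\rho^*.
\end{equation}
Suppose that no $m+\ang\nu$, with $\nu$ a non-zero exponent of $G$, has a divisor in $\cP$. The three operators in parentheses are multiples of $P^r$ and involve only these exponents. So their values have bounded denominators by Lemma~\ref{lem:integral}. By Lemma~\ref{lem:size}(3), they vanish unless $m$ lies in a set of size $O(1)$. Outside that set, \eqref{eq:derivative} gives $G\rho^*(pd)=0$. But $\rho^*(pd)-b_d/p$ is $p$-integral by the minimality of $d$, and the other terms of $G\rho^*(pd)$ are $p$-integral because $p\nmid\ang\nu$. This contradiction proves the claim.

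We next count the relations \eqref{eq:edge} with a given $d'$, which is again a small combination. We have $p\nmid kd'$ and $k[d']\wedge[h]=p[d]\wedge[h]$. So $p$ divides the numerators of the small non-zero vector $[d']\wedge[h]$, which leaves $O(1)$ choices of $(h,p)$. The integer $k\ll N/d'$ is then determined modulo $p$, and it determines $d$.

Put $\cA_0=\{d_0\}$ and $Y_0=K$. For $i\le11$, we construct sets $\cA_i\subset\cP$ of small combinations with $Y_i/2<N/d\le Y_i$ for $d\in\cA_i$, where
\[
K^{1/4}\le Y_i\le K,\qquad|\cA_i|Y_i\ge K^{1+i/5}.
\]
Given $\cA_i$, there are $\gg|\cA_i|Y_i/\log K$ relations \eqref{eq:edge} with $d\in\cA_i$. A proportion $\gg1/\log K$ of them have $N/d'$ in one interval $(Y_{i+1}/2,Y_{i+1}]$ with $1\le Y_{i+1}\le K$. Let $\cA_{i+1}$ be the set of these $d'$. Each occurs $\ll1+Y_{i+1}/Y_i$ times. With \eqref{eq:primitive}, we get
\[
Y_{i+1}^3\gg|\cA_{i+1}|Y_{i+1}\gg|\cA_i|Y_i\min(Y_i,Y_{i+1})(\log K)^{-2}.
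\]
This gives first $Y_{i+1}\ge K^{1/4}$, and then the bound for $|\cA_{i+1}|Y_{i+1}$. For $i=11$ we obtain $K^{16/5}\ll K^3$, which is false.
\end{proof}

\section{Irreducibility and Dehn surgery}
\label{sec:proofs}
\subsection{The proofs of Theorems~\ref{thm:finite} and \ref{thm:sparse}}
\begin{proposition}
\label{prop:main}
There is no sequence of exceptional $n\to\infty$ with polynomials $g,g'$ as in Section~\ref{sec:sums}.
\end{proposition}

\begin{proof}
Let $Z=P^{r+1}f_n$ in case (I) and $Z=P^{r+1}f_nf_{n'}$ in case (II), with $R=2CJ+1$ and $r$ large. By Proposition~\ref{prop:upper}, $\rho^*$ and $\rho^+$ differ at $O(1)$ points up to $2RN$. So Lemmas~\ref{lem:size}(3) and \ref{lem:integral} show that $P^r\rho^*$ is non-zero at only $O(1)$ points up to $RN$. By \eqref{eq:Leibniz}, the same holds for $P^{r+1}\sigma^*$.

The function $\Omega(t)=\sum_{m\ge1}\sigma^*(m)t^{-m}$ is rational, and its poles are simple and lie among the roots of $Z$. Hence $U_1=Z\Omega$ is a polynomial, and by the above it has $O(1)$ terms. So does $U_2=U_1-tZ_t$.

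Let $\tau$ be a root of the non-cyclotomic part of $f_n$. By Lemma~\ref{lem:basic}, it is a simple root of $Z$. The residue of $\Omega$ at $\tau$ is $\tau$ if $g(\tau)=0$, and $0$ otherwise. Thus $U_2(\tau)=0\neq U_1(\tau)$ in the first case, and $U_1(\tau)=0\ne U_2(\tau)$ in the second.

It follows that $f_n$ divides $\Phi U_1U_2$ in $\Q[t^{\pm1}]$, where $\Phi$ is the cyclotomic part of $f_n$ and has bounded degree. It does not divide $\Phi U_1$. By Lemma~\ref{lem:prime}, it divides $U_2$ along a subsequence. Then $g$ is the whole non-cyclotomic part of $f_n$, so $n$ is not exceptional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Suppose that infinitely many $n$ are exceptional. Choose non-cyclotomic factors $g$ of the $f_n$, which along a subsequence have one type. Let $P_i$ be a monic irreducible factor of $P$ having a root $\alpha$ with $|\alpha|_v>1$ for some $v$. By hypothesis, $v$ is unique and these roots are conjugate over $\Q_v$. Since $g\in\Q[t]$, it has the same number $a_i$ of roots near each of them. So $g'=\prod_iP_i^{a_i}$ has the type of $g$. This contradicts Proposition~\ref{prop:main} in case (I).
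\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Apply Proposition~\ref{prop:main} with $g'=1$. It shows that, for large exceptional $n$, every non-cyclotomic factor of $f_n$ has an outer root at some $v\in\cV$. So there are at most $B_1$ such factors, with $B_1$ depending only on $F$. By Lemma~\ref{lem:basic}(2), $f_n$ shares a non-cyclotomic factor with at most $B_1J$ of the polynomials $f_{n'}$.

Let $B_2$ be the number of types, and put $B=B_1B_2J$. Choose one non-cyclotomic factor for each large exceptional $n$. If $[X,CX]$ contains more than $B$ exceptional integers, then more than $B_1J$ of the chosen factors have the same type. Two of them are then as in case (II). By Proposition~\ref{prop:main}, this cannot happen for arbitrarily large $X$.

The number of exceptional $n\le X$ is therefore at most $B\log X/\log C+O_C(1)$, and $C$ is arbitrary.
\end{proof}

\begin{remark}
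\label{rem:Kummer}
The non-admissible $n$ reduce to admissible ones. On a geometric component of $F=0$, the functions $x,y$ are multiplicatively independent modulo constants. The group they generate has a finite index $e$ in its saturation among the non-zero functions modulo constants. If $y/x^n$ is a $k$th power, then $k\mid e$. By Kummer theory, $F(x,x^ny^{ek})$ has the same number of absolutely irreducible factors for all $k\ge1$.

Hence, if $n=i+em$ with $0\le i<e$, then $m$ is admissible for every irreducible factor of $F(x,x^iy^e)$. These finitely many factors inherit our assumptions. Under the hypothesis of Theorem~\ref{thm:finite}, their specializations at $(t,t^m)$ thus give the complete factorization of $f_n$, up to cyclotomic factors, for all large $n$.
\end{remark}

\subsection{Dehn surgery and examples}
\begin{proof}[Proof of Corollary~\ref{cor:surgery}]
The leading coefficient of $A_K$ in either variable is a monomial, or a monomial times an edge polynomial. The roots of edge polynomials are roots of unity~\cite{CCGLS}. So the non-zero roots of $P$ are roots of unity, and Theorem~\ref{thm:finite} applies.
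\end{proof}

If $P$ has a simple root $\alpha\ne0$, then every $n$ is admissible. Indeed, $1/y$ is a local parameter of the curve at $(\alpha,\infty)$, where $x$ is a unit. So $z^e-y/x^n$ is irreducible over the function field.

\begin{example}
Let $K=5_2$. Its $A$-polynomial is irreducible~\cite{HoSh}, and its leading term in $M$ is $(L-1)M^{14}$ (see \cite[Section~2]{KiNo}). For $F=x^3A_K(x^{-1},y)$, we get $P=x^2(1-x)$. Hence, for all large $n$, the non-cyclotomic part of $A_K(t^{-1},t^n)$ is irreducible, of degree $14n+O(1)$. In other words, among the irreducible $\mathit{SL}(2,\mathbb C)$-representations of $\pi_1(S^3_{1/n}(5_2))$, all longitudinal eigenvalues other than roots of unity are Galois conjugate.
\end{example}

\begin{example}
Let $P\in\Z[t]$ be non-constant and square-free, with $P(0)\ne0$, and suppose that it is prime to $P^*(t)=t^{\deg P}P(1/t)$. By Theorem~\ref{thm:sparse}, the non-cyclotomic part of $t^nP(t)\pm P^*(t)$ is irreducible for all but $o(\log X)$ integers $n\le X$. Here $P$ may have any number of roots outside the unit circle.
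\end{example}

By Proposition~\ref{prop:main}, the full conjecture for the polynomials $F(t,t^n)$ would follow from a positive answer to the next question.

\begin{problem}
For all large $n$, does $f_n$ have a non-cyclotomic factor whose type is that of a polynomial over $\Q$ with roots among the roots of $P$?
\end{problem}

\end{document}
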